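\documentclass[10pt]{amsart}
\usepackage{amssymb}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{exa}[thm]{Example}

\newcommand{\C}{{\mathbb{C}}}
\newcommand{\cZ}{{\mathcal{Z}}}
\newcommand{\cC}{{\mathcal{C}}}
\newcommand{\id}{{\mathrm{id}}}
\newcommand{\Index}{{\mathrm{Index}}}
\newcommand{\diag}{{\mathrm{diag}}}
\newcommand{\ep}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\ca}{C*-algebra}
\newcommand{\lip}[2]{{}_A\langle #1, #2 \rangle}

\title{Jiang-Su absorption for inclusions of C*-algebras of finite index}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider a unital inclusion $A \subset B$ of separable \ca s with finite
Watatani index.
We prove that $A$ absorbs the Jiang-Su algebra $\cZ$ if and only if $B$ does.
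No assumption is made about simplicity, nuclearity, traces, depth,
or Rokhlin properties.
If in addition $A$ has trivial center and the depth is finite,
then the inclusion itself absorbs $\cZ.$
More generally, every action of a unitary fusion category on a separable
unital $\cZ$-stable \ca\ is equivariantly $\cZ$-stable.
We give applications to crossed products and nuclear dimension,
and an example showing that the hypothesis on the depth can't be omitted.
\end{abstract}

\maketitle

\section{Introduction}\label{S:Intro}

Let $\cZ$ be the Jiang-Su algebra~\cite{JS}.
A \ca~$A$ is {\emph{$\cZ$-stable}} if $A \cong A \otimes \cZ.$
An inclusion $A \subset B$ is {\emph{$\cZ$-stable}} if some isomorphism
$B \to B \otimes \cZ$ carries $A$ onto $A \otimes \cZ.$
For infinite dimensional simple separable unital nuclear \ca s,
$\cZ$-stability is the regularity hypothesis needed for classification.
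It is equivalent to finite nuclear dimension (\cite{Wi}, \cite{CETWW})
and, by the recent preprint~\cite{OAI}, to strict comparison.

The corresponding property of II$_1$ factors, the McDuff property,
is shared by a factor and its subfactors of finite index
(Proposition~1.11 of~\cite{PP}).
Whether $\cZ$-stability behaves in the same way for inclusions of finite
Watatani index has been an open problem.
Osaka and Teruya proved that it passes from $B$ to $A$ when the conditional
expectation has the Rokhlin property~\cite{OT1} and, for simple nuclear
algebras, when it has the tracial Rokhlin property~\cite{OT2}.
The results on crossed products known to us either assume a condition of
Rokhlin type (\cite{HW}, and recently~\cite{ELNW}), or require simplicity
and nuclearity (\cite{MS}, \cite{Sz}, \cite{GHV}).

There is a second problem, whose subfactor version goes back to~\cite{Bi}:
when does the inclusion itself absorb $\cZ$?
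Sarkowicz~\cite{Sa} characterized this property by central sequences.
Evington, Gir\'{o}n Pacheco, and Jones~\cite{EGJ} did the same for actions
of tensor categories, and verified the property for a class of actions on
AF~algebras.
To our knowledge, it was not known to be automatic for inclusions of finite
depth, or for actions of fusion categories, even on classifiable algebras.

We solve both problems for separable unital \ca s.
Our main result, Theorem~\ref{T:Main}, says that if $1 \in A \subset B$ has
index-finite type, then $A$ is $\cZ$-stable if and only if $B$ is.
Theorem~\ref{T:Fusion} says that every action of a unitary fusion category
on a $\cZ$-stable algebra is equivariantly $\cZ$-stable.
As a corollary, an inclusion of finite depth is $\cZ$-stable as soon as $A$
is $\cZ$-stable and has trivial center.

Our strategy has a parallel in the cancellation theorem of Jeong, Osaka,
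Phillips, and Teruya~\cite{JOPT}.
Their idea is that a quasi-basis gives an estimate which, although far from
sharp, holds uniformly for arbitrarily small pieces of the algebra, and that
such a uniform estimate is enough.
They estimate the stable ranks of small corners.
We use the quasi-basis, in Section~\ref{S:Central}, to bound the index of
inclusions between central sequence algebras.
As an intermediate result, we show in Section~\ref{S:Index} that such a bound
carries the absence of compact operators in irreducible representations
from one algebra to the other far enough to exclude characters.

The remaining ingredient, Theorem~\ref{T:Char}, produces a copy of $\cZ$
from the absence of characters.
It follows the same pattern: we find one constant which works however finely
the unit is divided, and then remove the constant by using small orthogonal
elements.
The statement is the one asked for by Dadarlat and Toms~\cite{DT} and by
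Kirchberg and R{\o}rdam~\cite{KR2}.
We believe that the collection containing~\cite{OAI} also announces a
solution of their problem, as well as results on amenable group actions on
simple nuclear algebras, but we have not seen those manuscripts.
We therefore claim no priority for Theorem~\ref{T:Char}, and we prove it
in full.

\section{Finite index and compact operators}\label{S:Index}

Let $1 \in A \subset B$ be an inclusion of unital \ca s, and let
$E \colon B \to A$ be a faithful conditional expectation.
In the terminology of~\cite{Wa}, $E$ has {\emph{index-finite type}} if it has
a {\emph{quasi-basis}}, meaning $u_1, \ldots, u_n \in B$ such that
\[
b = \sum_{i = 1}^n u_i E (u_i^* b) = \sum_{i = 1}^n E (b u_i) u_i^*
\]
for all $b \in B.$
The element $\Index (E) = \sum_{i} u_i u_i^*$ is then positive, invertible,
and central in $B$ (Proposition~1.2.8 and Lemma~2.3.1 of~\cite{Wa}).
An inclusion has index-finite type if it admits such an expectation.

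Inclusions of central sequence algebras need not have a quasi-basis.
What they retain is the Pimsner-Popa inequality.

\begin{dfn}\label{D:Bdd}
Let $1 \in C \subset D$ be an inclusion of unital \ca s, and let $K \geq 1.$
A conditional expectation $E \colon D \to C$ is {\emph{$K$-bounded}} if
$K \cdot E - \id_D$ is completely positive.
\end{dfn}

The next example is well known.

\begin{exa}\label{E:PP}
If $E \colon B \to A$ has a quasi-basis $u_1, \ldots, u_n,$ then $E$ is
$K$-bounded with $K = \| \Index (E) \|.$
Indeed, let $u$ be the row $(u_1, \ldots, u_n),$ let
$b = (b_1, \ldots, b_r)$ be any row over $B,$ and let $y$ be the matrix
$( E (u_i^* b_j) )_{i, j}.$
Then $b = u y$ and $y^* y = ( E (b_j^* b_l) )_{j, l},$ so
\[
( b_j^* b_l )_{j, l} = y^* u^* u y \leq K \cdot ( E (b_j^* b_l) )_{j, l}.
\]
Every positive element of $M_r (B)$ is a sum of matrices of the form $b^* b.$
\end{exa}

A \ca\ is {\emph{nowhere scattered}} if no irreducible representation has a
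nonzero compact operator in its image.
(This is one of the equivalent conditions in~\cite{TV}.)
We will detect compact operators as follows.
\begin{itemize}
\item[($*$)]
Let $a$ be a positive operator and let $w \geq 0.$
If $a$ is the sum of a compact operator and an operator between $0$ and $w,$
and if $\| a \| > w,$ then $(a - w)_{+}$ is compact and nonzero.
\end{itemize}

Given $E \colon D \to C,$ write $X$ for the right Hilbert $C$-module obtained
from $D$ and the inner product $\langle x, y \rangle = E (x^* y).$
The algebra $D$ acts on $X$ by left multiplication.

\begin{lem}\label{L:Mult}
Let $E \colon D \to C$ be $K$-bounded, and let $\pi$ be an irreducible
representation of $D$ on $H.$
Let $H_0 \subset H$ be a closed subspace which is invariant under $\pi (C).$
Then $\mu (x \otimes \eta) = \pi (x) \eta$ defines a bounded operator
$\mu \colon X \otimes_C H_0 \to H$ which intertwines the actions of $D,$
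and $\mu \mu^*$ is a scalar $w (H_0).$
The function $w$ is additive on orthogonal subspaces, and
$1 \leq w (H_0) \leq K$ whenever $H_0 \neq 0.$
\end{lem}

\begin{proof}
For $x_i \in D$ and $\eta_i \in H_0,$ Definition~\ref{D:Bdd} gives
\[
\Big\| \sum_i \pi (x_i) \eta_i \Big\|^2
 \leq K \sum_{i, j} \big\langle \eta_i, \, \pi (E (x_i^* x_j)) \eta_j \big\rangle
 = K \Big\| \sum_i x_i \otimes \eta_i \Big\|^2.
\]
So $\| \mu \|^2 \leq K.$
Since $\mu$ is an intertwiner, $\mu \mu^*$ commutes with $\pi (D)$ and is a
scalar.
We have $\mu (1 \otimes \eta) = \eta$ and $\| 1 \otimes \eta \| = \| \eta \|,$
so $\| \mu \| \geq 1$ if $H_0 \neq 0.$
Finally, an orthogonal decomposition of $H_0$ into invariant subspaces gives
an orthogonal decomposition of $X \otimes_C H_0,$ whence additivity.
\end{proof}

\begin{thm}\label{T:Scat}
Let $1 \in C \subset D$ be an inclusion of unital \ca s, and let
$E \colon D \to C$ be a $K$-bounded conditional expectation.
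\begin{enumerate}
\item\label{T:Scat:1}
If $C$ is nowhere scattered, then so is $D.$
\item\label{T:Scat:2}
If $D$ is nowhere scattered, then $C$ has no characters.
\end{enumerate}
\end{thm}

\begin{proof}
We prove~(\ref{T:Scat:1}) by contraposition.
Let $\pi$ be an irreducible representation of $D$ on $H$ whose image contains
a nonzero compact operator, and hence all of them.
By Lemma~\ref{L:Mult}, the commutant $\pi (C)'$ contains at most $K$ mutually
orthogonal nonzero projections.
So there is a nonzero subspace $H_0$ on which $\pi$ restricts to an
irreducible representation $\rho$ of $C.$

Let $\sigma$ be the representation of $D$ on $X \otimes_C H_0,$ and define an
isometry $V \colon H_0 \to X \otimes_C H_0$ by $V \eta = 1 \otimes \eta.$
Then
\[
V \rho (c) = \sigma (c) V
\quad {\mbox{and}} \quad
V^* \sigma (x) V = \rho (E (x))
\]
for $c \in C$ and $x \in D.$
Let $\mu$ be as in Lemma~\ref{L:Mult}, and set $w_0 = w (H_0)^{-1}.$
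Then $q = w_0 \mu^* \mu$ is a projection in $\sigma (D)',$ and the
corresponding subrepresentation of $\sigma$ is equivalent to $\pi.$
Since $\mu V$ is the inclusion of $H_0$ in $H,$ we have $V^* q V = w_0.$

Let $I$ be the ideal of all $x \in D$ for which $\pi (x)$ is compact, and let
$(e_{\lambda})$ be an approximate identity for $I.$
The net $\sigma (e_{\lambda})$ converges strongly to a projection
$z \in \sigma (D)'$ with $z \geq q.$
The operator $V^* z V$ commutes with $\rho (C),$ so it is a scalar $w_1.$
Now
\[
\rho (E (e_{\lambda}))
 = V^* q \sigma (e_{\lambda}) V + V^* (z - q) \sigma (e_{\lambda}) V.
\]
The first term is compact, and the second lies between $0$ and $w_1 - w_0.$
The sum converges strongly to $w_1,$ so for some $\lambda$ its norm exceeds
$w_1 - w_0.$
By~($*$), $\rho (C)$ contains a nonzero compact operator.

For~(\ref{T:Scat:2}), suppose that $\chi$ is a character of $C.$
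Extend it to a pure state of $D,$ with GNS representation $\pi$ on $H$ and
cyclic vector $\xi.$
Then $\pi (c) \xi = \chi (c) \xi$ for $c \in C,$ so $H_1 = \C \xi$ and
$H_2 = H_1^{\perp}$ are invariant under $\pi (C).$
Let $\mu,$ $\mu_1,$ and $\mu_2$ be the operators of Lemma~\ref{L:Mult} for
$H,$ $H_1,$ and $H_2.$

For $x \in D$ define $L_x \colon H \to X \otimes_C H$ by
$L_x \eta = x \otimes \eta.$
The rank one module operator $\theta_{x, y}$ satisfies
$\theta_{x, y} \otimes 1 = L_x L_y^*,$ and $\mu L_x = \pi (x).$
Therefore $\mu (\theta_{x, y} \otimes 1) \mu^* = \pi (x y^*).$
Moreover, the restriction of $\theta_{x, y} \otimes 1$ to $X \otimes_C H_1$
has rank at most one.
By linearity and continuity, for every compact module operator $k$ on $X$
we have
\[
\mu_1 (k \otimes 1) \mu_1^* + \mu_2 (k \otimes 1) \mu_2^*
 = \mu (k \otimes 1) \mu^* \in \pi (D),
\]
and the first term is a compact operator on $H.$
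Let $k$ run through an approximate identity for the compact module operators.
The second term stays between $0$ and $w (H_2),$ while the sum converges
strongly to $w (H_1) + w (H_2) > w (H_2).$
By~($*$), $D$ is not nowhere scattered.
\end{proof}

\begin{rmk}\label{R:Need}
In~(\ref{T:Scat:2}) it is not enough that $D$ contain a unital copy of $\cZ.$
Take $D = L (\ell^2),$ let $p$ be a rank one projection, and set
$E (x) = p x p + (1 - p) x (1 - p).$
Then $E$ is $2$-bounded and its range has a character.
This is why compact operators must be taken into account, and not just finite
dimensional representations.
\end{rmk}

\section{Central sequences and inclusions of finite depth}\label{S:Central}

For a separable unital \ca~$A,$ set
$A_{\infty} = \ell^{\infty} (A) / c_0 (A)$ and $F (A) = A_{\infty} \cap A'.$
Recall that $A$ is $\cZ$-stable if and only if there is a unital homomorphism
$\cZ \to F (A)$ (Theorem~2.2 of~\cite{TW}).
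Each strictly increasing sequence $(n_k)$ gives a unital endomorphism
$(x_n)_n \mapsto (x_{n_k})_k$ of $A_{\infty}.$
We call a unital C*-subalgebra of $F (A)$ {\emph{invariant}} if it is mapped
into itself by all of these endomorphisms.
Clearly $F (A)$ is invariant.

\begin{lem}\label{L:Reindex}
Let $G \subset F (A)$ be invariant, and let $S_1$ and $S_2$ be separable
unital C*-subalgebras of $G.$
Then there is a unital homomorphism $S_1 \to G$ whose range commutes with
$S_2.$
\end{lem}

\begin{proof}
Choose representing sequences $x^{(i)}$ and $y^{(j)}$ for countable dense
subsets of $S_1$ and $S_2.$
Since each $x^{(i)}$ is central, there are $n_1 < n_2 < \cdots$ such that
$\big\| \big[ x^{(i)}_{n_k}, y^{(j)}_k \big] \big\| < 1 / k$ for
$i, j \leq k.$
Restrict the corresponding endomorphism to $S_1.$
\end{proof}

\begin{lem}\label{L:FScat}
If $A$ is $\cZ$-stable, then $F (A)$ is nowhere scattered.
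\end{lem}

\begin{proof}
Otherwise there are an irreducible representation $\pi$ of $F (A)$ and
$a \in F (A)$ such that $\pi (a)$ is a rank one projection.
Lemma~\ref{L:Reindex} gives a unital copy of $\cZ$ in $F (A)$ which commutes
with $a.$
It acts on the range of $\pi (a)$ by a character, which is impossible.
\end{proof}

In general, neither of $F (A)$ and $F (B)$ contains the other.
As in the subfactor case~\cite{PP}, we compare both with a third algebra.

\begin{prp}\label{P:Two}
Let $1 \in A \subset B$ be an inclusion of separable unital \ca s, and let
$E \colon B \to A$ have index-finite type.
Set $K = \| \Index (E) \|$ and $D = B_{\infty} \cap A'.$
Then there are $K$-bounded conditional expectations from $D$ onto $F (A)$ and
from $D$ onto $F (B).$
\end{prp}

\begin{proof}
Applying $E$ termwise gives a conditional expectation
$B_{\infty} \to A_{\infty},$ which is $K$-bounded by Example~\ref{E:PP}.
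It is an $A$-bimodule map, so it takes $D$ onto $F (A).$

Let $u_1, \ldots, u_n$ be a quasi-basis, and for $x \in D$ set
$P_0 (x) = \sum_i u_i x u_i^*.$
For $b \in B,$ using the fact that $x$ commutes with $A$ at the second step,
we get
\[
b P_0 (x) = \sum_{i, j} u_j E (u_j^* b u_i) x u_i^*
 = \sum_{i, j} u_j x E (u_j^* b u_i) u_i^* = P_0 (x) b.
\]
So $P = \Index (E)^{-1} P_0$ is a completely positive map from $D$ to $F (B),$
and it is the identity on $F (B).$
Thus $P$ is a conditional expectation.

Let $u = (u_1, \ldots, u_n),$ and let
$q = ( E (u_i^*) E (u_j) )_{i, j} \in M_n (A).$
Since $\sum_i u_i E (u_i^*) = 1,$ we have $\sum_i E (u_i) E (u_i^*) = 1,$
so that $q$ is a projection.
It commutes with ${\widetilde{x}} = \diag (x, \ldots, x),$ and
$u q {\widetilde{x}} u^* = x.$
Therefore
\[
P_0 (x) - x = u (1 - q) {\widetilde{x}} (1 - q) u^*.
\]
So $P_0 - \id_D$ is completely positive.
Since $\Index (E)$ is central in $B_{\infty},$ so is $K \cdot P - P_0.$
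\end{proof}

We now turn to finite depth.
An {\emph{action}} of a unitary fusion category $\cC$ on $A$ is a unitary
tensor functor from $\cC$ to the category of right Hilbert $A$-modules with
unital adjointable left actions of $A.$
We use the same letter for an object and its bimodule, and write $d (X)$ for
the dimension of $X.$
Following~\cite{EGJ}, set
\[
F (A)^{\cC} = \Big\{ (x_n) \in F (A) \colon
 {\mbox{$\lim_{n} \| x_n \xi - \xi x_n \| = 0$ for all $X \in \cC$ and
 $\xi \in X$}} \Big\}.
\]

We need the following standard facts, obtained by applying the correspondence
between conjugates and left inner products in~\cite{KPW} to the standard
solutions of the conjugate equations in Section~3 of~\cite{LR}.
Each $X \in \cC$ has a left $A$-valued inner product $\lip{\cdot}{\cdot},$
for which the right action is adjointable.
It has a finite {\emph{left basis}} $(\xi_i),$ meaning that
$\xi = \sum_i \lip{\xi}{\xi_i} \xi_i$ for all $\xi \in X,$ and the right
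inner product satisfies $\sum_i \langle \xi_i, \xi_i \rangle = d (X) \cdot 1.$
Unitary morphisms of $\cC$ preserve the left inner products.
If $(\xi_i)$ and $(\eta_j)$ are left bases for $X$ and $Y,$ then their union
is a left basis for $X \oplus Y,$ and $(\xi_i \otimes \eta_j)$ is a left
basis for $X \otimes_A Y.$

The next proposition is a C*~version of the finiteness of the index of
Ocneanu's central sequence subfactor.
(See~\cite{EK}.)

\begin{prp}\label{P:Fusion}
Let a unitary fusion category $\cC$ act on a separable unital \ca~$A.$
Let $X_1, \ldots, X_r$ represent the simple objects, and set
$\Delta = \sum_l d (X_l)^2.$
Then $F (A)^{\cC}$ is an invariant C*-subalgebra of $F (A),$ and there is a
$\Delta$-bounded conditional expectation $F (A) \to F (A)^{\cC}.$
\end{prp}

\begin{proof}
We compute in the $A_{\infty}$-bimodules $\ell^{\infty} (X) / c_0 (X).$
For $X \in \cC$ with left basis $(\xi_i),$ define a completely positive map
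$\Theta_X \colon F (A) \to A_{\infty}$ by
\[
\Theta_X (x) = \sum_i \langle \xi_i, x \xi_i \rangle.
\]
Suppose $(\zeta_j)$ is another left basis, and set
$a_{i, j} = \lip{\xi_i}{\zeta_j}.$
Then $\xi_i = \sum_j a_{i, j} \zeta_j$ and
$\sum_i a_{i, j}^* a_{i, l} = \lip{\zeta_j}{\zeta_l}.$
Since $x$ commutes with $A,$ we get
\[
\sum_i \langle \xi_i, x \xi_i \rangle
 = \sum_{j, l} \big\langle \zeta_j, \, x \, \lip{\zeta_j}{\zeta_l} \zeta_l
   \big\rangle
 = \sum_j \langle \zeta_j, x \zeta_j \rangle.
\]
So $\Theta_X$ depends only on the isomorphism class of $X.$
For a unitary $u \in A,$ the family $(\xi_i u)$ is a left basis, whence
$u^* \Theta_X (x) u = \Theta_X (x).$
Thus $\Theta_X$ maps $F (A)$ to itself.
The facts above now give
\[
\Theta_A = \id, \quad
\Theta_X (1) = d (X), \quad
\Theta_{X \oplus Y} = \Theta_X + \Theta_Y, \quad
\Theta_{X \otimes Y} = \Theta_Y \circ \Theta_X.
\]

Set $Q = \Delta^{-1} \sum_l d (X_l) \Theta_{X_l}.$
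This map is unital and completely positive.
Since the unit object is one of the $X_l,$ the map $\Delta \cdot Q - \id$ is
completely positive, and in particular $Q$ is faithful.
In the fusion algebra, multiplying $\sum_l d (X_l) [X_l]$ by $[Y],$ on either
side, is the same as multiplying it by $d (Y).$
Therefore
\begin{equation}\label{E:Reg}
\Theta_Y \circ Q = Q \circ \Theta_Y = d (Y) Q
\end{equation}
for $Y \in \cC,$ and $Q \circ Q = Q.$

It remains to identify the range of $Q.$
If $c \in F (A)^{\cC},$ then $\Theta_Y (c) = d (Y) c$ for all $Y,$ so
$Q (c) = c.$
Conversely, suppose $Q (c) = c,$ and let $(\eta_j)$ be a left basis for $Y.$
By~(\ref{E:Reg}) we have $\Theta_Y (c) = d (Y) c$ and
$\Theta_Y (c^*) = d (Y) c^*.$
Hence
\[
\sum_j \langle c \eta_j - \eta_j c, \, c \eta_j - \eta_j c \rangle
 = \Theta_Y (c^* c) - d (Y) c^* c.
\]
This positive element of $F (A)$ is killed by $Q,$ again by~(\ref{E:Reg}),
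so it is zero.
Thus $c \eta_j = \eta_j c$ for all $j.$
The $\eta_j$ generate $Y$ as a left $A$-module, so $c \in F (A)^{\cC}.$

The set $F (A)^{\cC}$ is clearly a closed unital subalgebra, stable under
passage to subsequences.
It is selfadjoint because it is the range of $Q.$
\end{proof}

\begin{dfn}\label{D:Depth}
Let $1 \in A \subset B$ have index-finite type, and suppose that $A$ has
trivial center.
Regard $B$ as an $A$--$A$ bimodule with inner product $E (b^* c).$
The inclusion has {\emph{finite depth}} if, up to isomorphism, only finitely
many irreducible bimodules occur in the tensor powers of $B$ over $A.$
\end{dfn}

When $\Index (E) \in A,$ this is the usual notion, by Proposition~3.10
of~\cite{JOPT}.
The bimodule $B$ is its own conjugate, so in the case of finite depth it
generates a unitary fusion category $\cC$ acting on $A.$
By Example~\ref{E:PP}, the Hilbert module norm on $B$ is equivalent to its
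C*~norm.
Therefore $F (A)^{\cC} \subset A_{\infty} \cap B'.$

\section{Jiang-Su absorption for inclusions}\label{S:Abs}

In this section we prove the main theorems.
We start with the criterion mentioned in the introduction.
Let $Z_{2, 3}$ be the dimension drop algebra of continuous functions
$[0, 1] \to M_2 \otimes M_3$ whose values at $0$ and $1$ are in
$M_2 \otimes 1$ and $1 \otimes M_3.$

\begin{thm}\label{T:Char}
Let $C$ be a unital \ca\ with no characters.
Then for some $k$ there is a unital homomorphism from $Z_{2, 3}$ to the
maximal tensor power $C^{\otimes k}.$
\end{thm}

Until the end of the proof, $C$ is fixed and all tensor products are maximal.
A {\emph{tensor power}} is an algebra $S = C^{\otimes k}.$
Elements of $S,$ and relations among them, are carried without comment to the
larger tensor powers $S \otimes S'.$
We write $W (S)$ for the Cuntz semigroup of positive matrices over $S,$
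and $1$ for the class of the identity.
A class $x$ is {\emph{full}} if $1 \leq L x$ for some $L.$
The map $([a], [b]) \mapsto [a \otimes b],$ from $W (S) \times W (S')$ to
$W (S \otimes S'),$ is additive and order preserving in each variable.

Let
\[
T = \{ f \in C ([0, 1], M_2) \colon f (0) \in \C \cdot 1 \},
\]
and let $t \in T$ be the scalar coordinate function.
Any contraction $v$ with $v^2 = 0$ in a unital \ca\ determines a unital
homomorphism on $T$ sending $t e_{1, 2}$ to $v,$ and hence $t$ to
$| v | + | v^* |.$
(See~\cite{Lo}.)
We will also use the following result.

\begin{thm}[Proposition~5.1 of~\cite{RW}]\label{T:RW}
Let $S$ be a unital \ca.
Suppose that there are $\ep > 0$ and orthogonal elements $b_1 = x^* x$ and
$b_2 = x x^*$ in $S$ such that $1 - b_1 - b_2 \precsim (b_1 - \ep)_{+}.$
Then there is a unital homomorphism $Z_{2, 3} \to S.$
\end{thm}

The first lemma is standard.

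\begin{lem}\label{L:Sq}
There are $\delta > 0$ and contractions $v_1, \ldots, v_N \in C$ with
$v_a^2 = 0$ such that the elements $x_a = v_a^* v_a$ satisfy
$\sum_{a = 1}^N x_a^2 \geq N \delta.$
\end{lem}

\begin{proof}
Let $\pi$ be an irreducible representation and let $\xi$ be a unit vector.
Choose a unit vector $\eta \perp \xi.$
By Kadison transitivity, there are $b = b^*$ and $c$ in $C$ with
$\pi (b) \xi = \xi,$ $\pi (b) \eta = - \eta,$ and $\pi (c) \xi = \eta.$
Then $v = b_{-} c b_{+}$ satisfies $v^2 = 0$ and $\pi (v) \xi = \eta.$
So the closed face of states which vanish on $(v^* v)^2$ whenever $v^2 = 0$
contains no pure state, and is empty.
The conclusion follows from compactness of the state space.
\end{proof}

We fix $N,$ $\delta,$ $v_a,$ and $x_a$ as in Lemma~\ref{L:Sq}.
For $x \in C,$ let $m_n (x) \in C^{\otimes n}$ be the average of the $n$ copies
of $x$ in the individual tensor factors.
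The next proof uses the fact, familiar from mean field theory~\cite{RaW},
that these averages commute in the limit.

\begin{lem}\label{L:Split}
For every $r,$ some tensor power contains $r$ mutually orthogonal full
positive elements.
\end{lem}

\begin{proof}
A tensor product of full positive elements is full, so it suffices to take
$r = 2.$

Let $m (x)$ be the image of $(m_n (x))_n$ in
$\prod_n C^{\otimes n} / \bigoplus_n C^{\otimes n}.$
The map $m$ is linear, unital, and positive.
Since $\| [m_n (x), m_n (y)] \| \leq 2 \| x \| \cdot \| y \| / n,$ its range
generates a commutative unital \ca~$M.$

Call $\Phi \colon C \to C$ {\emph{inner}} if
$\Phi (x) = \sum_i w_i^* x w_i$ for a finite family in $C$ with
$\sum_i w_i^* w_i = 1.$
Using the elements $w_{i_1} \otimes \cdots \otimes w_{i_n},$ we get an inner
map $\Phi_n$ on $C^{\otimes n}$ which acts as $\Phi$ in each factor of an
elementary tensor.
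For fixed $y_1, \ldots, y_l \in C,$ we have
\[
\lim_{n \to \infty} \big\| \Phi_n \big( m_n (y_1) \cdots m_n (y_l) \big)
 - m_n (\Phi (y_1)) \cdots m_n (\Phi (y_l)) \big\| = 0.
\]
Indeed, on expanding both products, the terms involving $l$ distinct tensor
factors agree, and the proportion of other terms tends to zero.
So the maps $\Phi_n$ induce a unital endomorphism ${\widetilde{\Phi}}$ of $M,$
with ${\widetilde{\Phi}} (m (x)) = m (\Phi (x)).$

For $1 \leq a \leq N$ and $s \in [0, 1],$ define an inner map by
\[
\Phi_{a, s} (x) = (1 - s) x
 + s \big( v_a^* x v_a + (1 - x_a)^{1/2} x (1 - x_a)^{1/2} \big).
\]
Because $v_a^2 = 0,$ we have $\Phi_{a, s} (x_a) = x_a - s x_a^2.$
Set
\[
h_n = \cos \Big( 8 \pi \delta^{-2} \sum_{b = 1}^N m_n (x_b)^2 \Big),
\]
and let $h \in M$ be the image of $(h_n)_n.$

Let $\gamma$ be a character of $M.$
Then $\ph = \gamma \circ m$ is a state of $C,$ so there is $a$ with
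$\ph (x_a^2) \geq \delta.$
The function
\[
g (s) = \sum_{b = 1}^N \ph ( \Phi_{a, s} (x_b) )^2
\]
is a sum of squares of affine functions of $s,$ one of which has slope
$- \ph (x_a^2).$
So $g (0) - 2 g (\frac{1}{2}) + g (1) \geq \delta^2 / 2,$ and the range of $g$
is an interval of length at least $\delta^2 / 4.$
Therefore
$\gamma \big( {\widetilde{\Phi}}_{a, s} (h) \big)
 = \cos ( 8 \pi \delta^{-2} g (s) )$
takes both of the values $1$ and $-1$ as $s$ varies.

By compactness of the character space of $M,$ there is a finite set
${\mathcal{F}}$ of inner maps such that
$\sum_{\Phi \in {\mathcal{F}}} {\widetilde{\Phi}} (h_{\pm}) \geq \frac{1}{2}$
for both choices of sign.
For large $n$ we then have
$\sum_{\Phi \in {\mathcal{F}}} \Phi_n ( (h_n)_{\pm} ) \geq \frac{1}{4}.$
Inner maps preserve ideals, so $(h_n)_{+}$ and $(h_n)_{-}$ are full.
\end{proof}

We identify $T^{\otimes k}$ with an algebra of functions
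$[0, 1]^k \to M_2^{\otimes k}.$
Let $t_1, \ldots, t_k$ be the coordinate functions, and let
$t_{(1)} \geq \cdots \geq t_{(k)}$ be their decreasing rearrangement.
The use of the flip to combine commuting cones is known (see~\cite{KR1});
we need a version which keeps track of all the coordinates.

\begin{lem}\label{L:Sort}
There is a unital endomorphism $\sigma$ of $T^{\otimes k}$ such that
$\sigma (t_i) = t_{(i)}$ for $1 \leq i \leq k.$
\end{lem}

\begin{proof}
First let $k = 2.$
Then $T \otimes T$ consists of the functions $f$ with
$f (t_1, 0) \in M_2 \otimes 1$ and $f (0, t_2) \in 1 \otimes M_2.$
Choose a continuous path $U (s)$ of unitaries in $M_2 \otimes M_2$ such that
$U (0) = 1$ and $U (1)$ implements the flip.
Set $\sigma (f) (0, 0) = f (0, 0),$ and elsewhere set
\[
\sigma (f) (t_1, t_2)
 = U \Big( \frac{t_2}{t_1 + t_2} \Big) \, f \big( t_{(1)}, t_{(2)} \big) \,
   U \Big( \frac{t_2}{t_1 + t_2} \Big)^*.
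\]
This function is continuous at the origin because $f (0, 0)$ is a scalar, and
it satisfies the two boundary conditions.

For general $k,$ applying this endomorphism to the factors $i$ and $i + 1$
composes scalar functions with the map which puts these two coordinates in
decreasing order.
A fixed finite composition of such maps (bubble sort) puts every $k$-tuple in
decreasing order.
Let $\sigma$ be the corresponding composition of endomorphisms.
\end{proof}

The point of the next lemma is that $N$ does not depend on $j.$
It gives a uniform bound for the covering numbers of~\cite{KR2}.

\begin{lem}\label{L:Cov}
For every $j \geq 1$ there are a tensor power $S$ and
$z_1, \ldots, z_N \in W (S)$ such that $2^j z_a \leq 1$ for all $a$ and
$1 \leq 2^j (z_1 + \cdots + z_N).$
\end{lem}

\begin{proof}
Choose $k \geq j$ with $k > j / \delta.$
For $y \in M_2^{\otimes j},$ the function
$\min (t_1, \ldots, t_j) (y \otimes 1)$ is in $T^{\otimes k}.$
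Letting $y$ run through the diagonal matrix units, we see that
$\min (t_1, \ldots, t_j)$ is a sum of $2^j$ orthogonal equivalent positive
elements.
By Lemma~\ref{L:Sort}, so is $t_{(j)}.$

Let $\pi_a \colon T \to C$ be the homomorphism determined by $v_a,$ and set
$h_a = \pi_a^{\otimes k} ( t_{(j)} ) \in C^{\otimes k}.$
Then $[h_a] = 2^j z_a$ for some $z_a,$ and $2^j z_a \leq 1.$
We have $t_1 + \cdots + t_k \leq j + k t_{(j)}$ and $\pi_a (t) \geq x_a^2.$
Therefore
\[
\sum_{a = 1}^N h_a
 \geq m_k \Big( \sum_{a = 1}^N x_a^2 \Big) - \frac{N j}{k}
 \geq N \Big( \delta - \frac{j}{k} \Big) > 0.
\]
So $\sum_a h_a$ is invertible, and $1 \leq \sum_a [h_a].$
\end{proof}

Divisibility in one tensor factor gives comparison in another, as
in~\cite{RR}.

\begin{lem}\label{L:Comp}
Let $S$ be a tensor power, and let $x, y_1, \ldots, y_N \in W (S).$
Suppose that there are integers $k > l \geq 1$ such that $k x \leq l y_a$ for
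all $a.$
Then $x \leq y_1 + \cdots + y_N$ in a larger tensor power.
\end{lem}

\begin{proof}
Choose $n = 2^j$ so large that $\lceil n / k \rceil l \leq n.$
Then $n x \leq n y_a$ for all $a.$
Using $z_1, \ldots, z_N \in W (S')$ as in Lemma~\ref{L:Cov}, we get
\[
x \otimes 1 \leq \sum_a x \otimes n z_a = \sum_a n x \otimes z_a
 \leq \sum_a n y_a \otimes z_a = \sum_a y_a \otimes n z_a
 \leq \sum_a y_a \otimes 1. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:Char}]
We claim that some tensor power contains a full element $v$ with $v^2 = 0.$
Use Lemma~\ref{L:Split} to choose orthogonal positive elements
$p_1, \ldots, p_{2 N},$ and $L_0,$ such that $1 \leq L_0 [p_i]$ for all $i.$
Apply Lemma~\ref{L:Cov} with $2^j > N L_0,$ and set $z = z_1 + \cdots + z_N.$
Then $z$ is full and $2^j z \leq N \cdot 1 \leq N L_0 [p_i].$
Two applications of Lemma~\ref{L:Comp} give, in some tensor power $S,$
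\[
z \leq [p_1] + \cdots + [p_N]
\quad {\mbox{and}} \quad
z \leq [p_{N + 1}] + \cdots + [p_{2 N}].
\]
So $2 z \leq 1.$
Write $z = [c],$ and choose $\ep > 0$ such that $c_0 = (c - \ep)_{+}$ is full.
Since $c \oplus c \precsim 1,$ there are rows $r_1$ and $r_2$ over $S$ with
$r_1^* r_1 = r_2^* r_2 = c_0$ and $r_1^* r_2 = 0.$
Then $v = r_1 r_2^* \in S$ satisfies $v^2 = 0$ and $r_1^* v r_2 = c_0^2.$
This proves the claim.

After scaling, $v$ determines a unital homomorphism $\pi_0 \colon T \to S$ for
which $\pi_0 (t)$ is full.
So $\pi_0 ( (t - \ep_0)_{+} )$ is full for some $\ep_0 > 0.$
Precomposing with the change of variable $t \mapsto \min (1, \, t / 2 \ep_0),$
we get a unital homomorphism $\pi \colon T \to S$ for which
$s = \big[ \pi \big( (t - \frac{1}{2})_{+} \big) \big]$ is full,
say $1 \leq L s.$
Set $y = \big[ \pi \big( (\frac{1}{2} - t)_{+} \big) \big].$
Then $y + s \leq 1,$ so
\begin{equation}\label{E:Small}
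(L + 1) y \leq L y + L s \leq L \cdot 1.
\end{equation}

By Lemma~\ref{L:Split}, there are orthogonal positive elements
$q_1, \ldots, q_N$ in a tensor power $S',$ and $L',$ such that
$1 \leq L' [q_a]$ for all $a.$
Choose $k$ such that
\[
(L + 1)^k > 2 L^{k + 1} L'.
\]
With $\sigma$ as in Lemma~\ref{L:Sort}, define $\psi \colon T \to S^{\otimes k}$
by
$\psi (f) = \pi^{\otimes k} ( \sigma (f \otimes 1 \otimes \cdots \otimes 1) ).$
For a scalar function $g$ we have
$\psi (g) = \pi^{\otimes k} ( g (t_{(1)}) ).$
Set $f = \min (1, 2 t),$ and set
\[
b_i = \psi (f e_{i, i}), \quad
x = [1 - b_1 - b_2], \quad {\mbox{and}} \quad
w = \big[ (b_1 - \tfrac{1}{2})_{+} \big].
\]
The function $1 - f (t_{(1)})$ is nonzero exactly where all the $t_i$ are less
than $\frac{1}{2},$ so $x = y \otimes \cdots \otimes y.$
The function $\big( f (t_{(1)}) - \frac{1}{2} \big)_{+}$ is nonzero wherever
$t_1 > \frac{1}{2},$ so $s \otimes 1 \otimes \cdots \otimes 1 \leq 2 w.$
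Thus $1 \leq 2 L w.$
Using~(\ref{E:Small}) in each of the $k$ factors, we get, in
$W (S^{\otimes k} \otimes S'),$
\[
(L + 1)^k x \leq L^k \cdot 1 \leq 2 L^{k + 1} L' \, (w \otimes [q_a])
\]
for all $a.$
Lemma~\ref{L:Comp} now gives $x \leq \sum_a w \otimes [q_a] \leq w$ in a larger
tensor power.
The elements $b_1$ and $b_2$ are orthogonal, and are equivalent by means of
$\psi (f^{1/2} e_{2, 1}).$
So Theorem~\ref{T:RW} applies.
\end{proof}

\begin{cor}\label{C:Embed}
Let $A$ be a separable unital \ca, and let $G \subset F (A)$ be an invariant
C*-subalgebra with no characters.
Then there is a unital homomorphism $\cZ \to G.$
\end{cor}

\begin{proof}
Apply Lemma~\ref{L:Sq} to $G.$
The separable subalgebra $C = C^* (1, v_1, \ldots, v_N)$ has no characters,
since characters vanish on elements of square zero.
Repeated use of Lemma~\ref{L:Reindex} gives unital homomorphisms
$C^{\otimes k} \to G$ for all $k.$
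By Theorem~\ref{T:Char}, there is a unital homomorphism $Z_{2, 3} \to G.$
Using Lemma~\ref{L:Reindex} again, we get a unital homomorphism from the
infinite tensor power of $Z_{2, 3}$ to $G.$
This tensor power is $\cZ$-stable by Theorem~1.1 of~\cite{DT}, so it contains
$\cZ$ unitally.
\end{proof}

We can now prove the main result.
There is no restriction on the depth.

\begin{thm}\label{T:Main}
Let $1 \in A \subset B$ be an inclusion of separable unital \ca s with
index-finite type.
Then $A$ is $\cZ$-stable if and only if $B$ is $\cZ$-stable.
\end{thm}

\begin{proof}
Suppose that $A$ is $\cZ$-stable, and set $D = B_{\infty} \cap A'.$
By Lemma~\ref{L:FScat}, $F (A)$ is nowhere scattered.
Proposition~\ref{P:Two} allows us to apply Theorem~\ref{T:Scat} to both
$F (A) \subset D$ and $F (B) \subset D.$
Part~(\ref{T:Scat:1}), applied to the first inclusion, shows that $D$ is
nowhere scattered.
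Part~(\ref{T:Scat:2}), applied to the second, shows that $F (B)$ has no
characters.
By Corollary~\ref{C:Embed}, there is a unital homomorphism $\cZ \to F (B).$
So $B$ is $\cZ$-stable.

For the converse, keep the same algebra $D$ and exchange the roles of $F (A)$
and $F (B).$
\end{proof}

An action of $\cC$ on $A$ is {\emph{equivariantly $\cZ$-stable}} if it is
cocycle conjugate to its tensor product with the trivial action on $\cZ.$
By the main theorem of~\cite{EGJ}, for separable unital $A$ this holds if and
only if $\cZ$ embeds unitally in $F (A)^{\cC}.$

\begin{thm}\label{T:Fusion}
Let a unitary fusion category $\cC$ act on a separable unital $\cZ$-stable
\ca~$A.$
Then $\cZ$ embeds unitally in $F (A)^{\cC}.$
Thus the action is equivariantly $\cZ$-stable.
\end{thm}

\begin{proof}
By Lemma~\ref{L:FScat}, Proposition~\ref{P:Fusion}, and
Theorem~\ref{T:Scat}(\ref{T:Scat:2}), $F (A)^{\cC}$ is an invariant subalgebra
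with no characters.
Apply Corollary~\ref{C:Embed}.
\end{proof}

\begin{cor}\label{C:Depth}
Let $1 \in A \subset B$ be an inclusion of separable unital \ca s with
index-finite type and finite depth, and suppose that $A$ has trivial center.
If either $A$ or $B$ is $\cZ$-stable, then the inclusion is $\cZ$-stable.
\end{cor}

\begin{proof}
By Theorem~\ref{T:Main}, $A$ is $\cZ$-stable.
Theorem~\ref{T:Fusion} and the discussion after Definition~\ref{D:Depth} give a
unital copy of $\cZ$ in $A_{\infty} \cap B',$ and hence in
$A_{\omega} \cap B'$ for any free ultrafilter $\omega.$
By~\cite{Sa}, this condition characterizes $\cZ$-stable unital inclusions of
separable \ca s.
\end{proof}

\section{Jiang-Su absorption for crossed products}\label{S:CrPrd}

We give two applications of Theorem~\ref{T:Main}, and then compare its
conclusion with that of Corollary~\ref{C:Depth}.

\begin{cor}\label{C:Hopf}
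Let a finite dimensional C*~Hopf algebra $H$ act on a separable unital
\ca~$A.$
Then $A \rtimes H$ is $\cZ$-stable if and only if $A$ is $\cZ$-stable.
\end{cor}

\begin{proof}
The Haar state of $H$ induces a faithful conditional expectation
$A \rtimes H \to A.$
(See~\cite{SP}.)
An orthonormal basis of $H$ with respect to this state is a quasi-basis.
Apply Theorem~\ref{T:Main}.
\end{proof}

\begin{cor}\label{C:Nuc}
Let $A$ be an infinite dimensional simple separable unital \ca\ with finite
nuclear dimension, and let $1 \in A \subset B$ have index-finite type.
Then $B$ is a finite direct sum of simple nuclear $\cZ$-stable \ca s, and has
nuclear dimension at most one.
\end{cor}

\begin{proof}
The algebra $B$ is separable, being a finitely generated $A$-module.
It is a finite direct sum of simple algebras by Theorem~3.3 of~\cite{Iz}.
It is nuclear, because the basic construction is a corner of a matrix algebra
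over $A$ and has a conditional expectation onto $B$~\cite{Wa}.
Since $A$ is $\cZ$-stable by~\cite{Wi}, so is $B,$ by Theorem~\ref{T:Main}.
The estimate on the nuclear dimension follows from~\cite{CETWW}.
\end{proof}

The hypothesis of finite depth can't be omitted from Corollary~\ref{C:Depth}.
The obstruction is the spectral gap of a Bernoulli shift, which was used for
the same purpose for group actions in~\cite{GL}.

\begin{exa}\label{E:Bern}
Let $F_2$ be the free group on generators $g$ and $h,$ and let $\alpha$ be the
Bernoulli shift on $A = \bigotimes_{F_2} \cZ \cong \cZ.$
Embed $A$ in $B = M_3 (A)$ by
$a \mapsto \diag ( a, \alpha_g (a), \alpha_h (a) ).$
The formula
\[
E (b) = \tfrac{1}{3} \big( b_{1, 1} + \alpha_g^{-1} (b_{2, 2})
 + \alpha_h^{-1} (b_{3, 3}) \big)
\]
defines a conditional expectation for which the elements
$\sqrt{3} \, e_{i, j}$ form a quasi-basis.
Both algebras are simple and $\cZ$-stable.

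Let $\tau$ be the tracial state of $A,$ and let $(x_n)$ represent an element of
$A_{\omega} \cap B'.$
Commutation with the matrix units says that $\| \alpha_g (x_n) - x_n \|$ and
$\| \alpha_h (x_n) - x_n \|$ tend to zero along $\omega.$
The representation of $F_2$ on $L^2 (A, \tau) \ominus \C 1$ is a multiple of
the regular representation, so it has no almost invariant vectors.
Hence $\lim_{\omega} \| x_n - \tau (x_n) \|_2 = 0,$ and
$(x_n) \mapsto \lim_{\omega} \tau (x_n)$ is a character of
$A_{\omega} \cap B'.$
Therefore the inclusion is not $\cZ$-stable.
\end{exa}

\begin{rmk}\label{R:Open}
We have treated only unital algebras.
Also, the category generated by $B$ in Example~\ref{E:Bern} is not amenable.
By analogy with the conjecture on amenable groups in~\cite{Sz}, one may ask
whether Theorem~\ref{T:Fusion} holds for all countably generated amenable
unitary tensor categories.
By Corollary~\ref{C:Embed}, it would suffice to show that $F (A)^{\cC}$ has no
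characters.
Our proof of this uses the finiteness of $\Delta$ in
Proposition~\ref{P:Fusion}, and we do not know the answer in general.
\end{rmk}

\end{document}
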